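\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{notation}[Prop]{Notation}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Bockstein theory of metrizable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The First Bockstein Theorem is shown to fail for Polish spaces. For each $n\ge2$ there is a Polish space $X$ with $\dim X=\dim_\Z X=n$ and $\dim_HX=n-1$ for every Bockstein group $H$. No other countable family of groups can serve as a basis either.

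We determine the theory that holds instead. It is governed by an order $\preceq$ on graded groups, defined by $\Hom$ and $\Ext$. For countable positive graded groups:

1. $A\preceq B$ if and only if $\dim_AX\le0$ implies $\dim_BX\le0$ for all metrizable $X$.

2. For each $A$ there is a Polish space $X$ such that $\dim_BX\le0$ holds exactly for those $B$ with $A\preceq B$.

Both statements follow from a classification of extension types. For countable connected CW complexes $K$ and $L$, the condition $K\in AE(X)$ implies $L\in AE(X)$ for all metrizable $X$ if and only if the $K$-nullification of $L$ is contractible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{notation}
The letters $K$, $L$, $N$ denote CW complexes, and $X$ denotes a metrizable space. A space is {\bf Polish} if it is separable and completely metrizable. Coefficient groups are Abelian, and homology and cohomology are reduced. We write $K\in AE(X)$ if every map from a closed subset of $X$ to $K$ extends over $X$. Thus $\dim X\le n$ means $S^n\in AE(X)$, and $\dim_GX\le n$ means $K(G,n)\in AE(X)$.
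\end{notation}

\begin{Def}
A graded group $A=\{A(k)\}_{k\in\Z}$ is {\bf positive} if $A(k)=0$ for $k\le0$, and {\bf countable} if each $A(k)$ is countable. The graded group with a single term $G$, in degree $k$, is denoted by $\Sigma^kG$. For positive $A$, the inequality $\dim_AX\le0$ means that $\dim_{A(k)}X\le k$ for all $k\ge1$.
\end{Def}

The {\bf Bockstein groups} are $\Q$, $\Z/p$, $\Z/p^\infty$ and $\Z_{(p)}$, for all primes $p$. Bockstein assigned to each group $G$ a set $\sigma(G)$ of them and proved that
\begin{equation}\label{bock}
\dim_GX=\sup\{\dim_HX\mid H\in\sigma(G)\}
\end{equation}
for compact $X$. This answered Alexandroff's question whether countably many coefficient groups determine all cohomological dimensions (see \cite{Ku}, \cite{Dr}).

We address the problem whether \eqref{bock} holds for all metrizable spaces. Dydak \cite{Dy1} proved it for torsion groups and showed that in general it is correct up to an error of one. Cencelj, Dydak, Mitra and Vavpeti\v c \cite{CDMV} call a metrizable space satisfying \eqref{bock} for all $G$ a {\bf Bockstein space}, and they characterize such spaces by means of $p$-adic coefficients. As far as we know, no metrizable space was known not to be a Bockstein space.

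We show that \eqref{bock} fails in both directions for $2$-dimensional Polish spaces (\ref{fail} and \ref{failtwo}). Alexandroff's question itself has a negative answer for these spaces (\ref{nobasis}). We also find all inequalities between cohomological dimensions with countable coefficients that do hold for metrizable spaces (\ref{compare} and \ref{groups}), and prove the corresponding realization theorem (\ref{realize}).

Our starting point is Dydak's algebra of dimension theory \cite{Dy2}. There a graded group $A$ is measured by the degrees in which $A\otimes C$ and $\Tor(A,C)$ begin, for all test groups $C$, and the resulting order accounts for Bockstein theory on compacta. We measure $A$ by $\Hom(A,C)$ and $\Ext(A,C)$. The geometric counterpart of the new order is the following notion from \cite{Bo} and \cite{Fa}.

\begin{Def}
Let $K$ be connected. A complex $N$ is {\bf $K$-null} if the inclusion of constant maps $N\to\Map(K,N)$ is a weak equivalence. A map is a {\bf $K$-equivalence} if it induces a weak equivalence on $\Map(-,N)$ for every $K$-null $N$. A space is {\bf $K$-acyclic} if its map to a point is a $K$-equivalence. Here spaces are replaced by CW approximations, and posets by their order complexes.
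\end{Def}

Our main theorem (\ref{main}) says that, for countable connected complexes, $K\in AE(X)$ implies $L\in AE(X)$ for all metrizable $X$ exactly when $L$ is $K$-acyclic.

Null complexes were used to construct compacta by Dydak and Walsh \cite{DW}, Levin \cite{Le} and Dydak \cite{Dy3}. Those constructions pass to finite subcomplexes at every stage, which requires finiteness assumptions on the null complex. We never pass to finite subcomplexes. A map defined on our limit space need not come from any finite stage, and we replace that property by a well-founded induction which uses only completeness (\ref{bar}). Solving one extension problem at each stage goes back to Edwards and Walsh \cite{Wa}. The reduction to countably many extension problems follows an idea of Olszewski \cite{Ol}.

CW complexes are absolute neighborhood extensors for metrizable spaces, and contractible ones are absolute extensors. So Borsuk's homotopy extension theorem applies, and the property $K\in AE(X)$ depends only on the homotopy type of $K$ and passes to retracts. Beyond these facts we rely on four known theorems. Below, $Q$ is the Hilbert cube.

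\begin{Thm}[see \cite{DI}]\label{cover}
Let $\mathcal U$ be an open cover of a space $Y$ that is closed under nonempty pairwise intersections, ordered by inclusion. Then $\operatorname{hocolim}_{V\in\mathcal U}V\to Y$ is a weak equivalence. In particular, if all members of $\mathcal U$ are contractible, then the poset $\mathcal U$ is weakly equivalent to $Y$.
\end{Thm}

\begin{Thm}[West and Chapman, see \cite{Ch}]\label{open}
If $L$ is a countable locally finite simplicial complex, then $L\times Q\times[0,1)$ is homeomorphic to an open subset of $Q$.
\end{Thm}

Every countable CW complex has the homotopy type of such an $L$.

\begin{Thm}[Bousfield and Dror Farjoun, see \cite{Fa}, \cite{CRT}]\label{gem}
Let $K$ be connected. Every complex $L$ admits a $K$-equivalence to a $K$-null complex $P_KL$. If $L=K(G,k)$ with $G$ Abelian and $k\ge1$, then $P_KL\simeq K(C,k)\times K(C',k+1)$ for some Abelian groups $C$ and $C'$.
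\end{Thm}

The last theorem is needed only in \ref{union}.

\begin{Thm}[see \cite{DD}]\label{split}
Let $K$ and $L$ be countable and let $X$ be separable. If the join $K*L$ is in $AE(X)$, then $X=Y\cup Y'$ with $K\in AE(Y)$ and $L\in AE(Y')$.
\end{Thm}

\section{Cohomological connectivity of graded groups}

\begin{Def}
The {\bf cohomological connectivity} of a graded group $A$ with respect to a group $C$ is
$$\con_C(A)=\inf\{j\mid \Hom(A(j),C)\oplus\Ext(A(j-1),C)\ne0\}.$$
We write $A\preceq B$ if $\con_C(A)\le\con_C(B)$ for all groups $C$. A group is regarded as a graded group concentrated in degree $0$.
\end{Def}

\begin{Rem}
The homological dimension $\dim_C(A)$ of \cite{Dy2} equals $\con_{C^*}(A)$, where $C^*=\Hom(C,\Q/\Z)$. So the order of \cite{Dy2} is obtained from $\preceq$ by allowing only character groups as test groups.
\end{Rem}

\begin{Prop}\label{basic}
\par 1. $\con_C(H_*(K))=\inf\{j\mid H^j(K;C)\ne0\}$.
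\par 2. If $B$ is a direct summand of $A$, then $A\preceq B$.
\par 3. $A\preceq B$ if and only if $A\preceq\Sigma^kB(k)$ for all $k$.
\par 4. For groups $G$, $H$ and any $k$, the relation $\Sigma^kH\preceq\Sigma^kG$ holds if and only if both of the following implications hold for all $C$:
\begin{align*}
\Hom(H,C)=0&\implies\Hom(G,C)=0,\\
\Hom(H,C)=\Ext(H,C)=0&\implies\Ext(G,C)=0.
\end{align*}
\end{Prop}

\begin{proof}
1) is the Universal Coefficient Theorem. The connectivity of a direct sum is the infimum of the connectivities of its summands, which gives 2) and 3). The number $\con_C(\Sigma^kG)$ is $k$, $k+1$ or $\infty$, and comparing these values gives 4).
\end{proof}

\begin{Prop}\label{rankone}
Let $G$ and $H$ be nonzero subgroups of $\Q$. Then $H\preceq G$ if and only if $\Hom(H,G)\ne0$.
\end{Prop}

\begin{proof}
If $\Hom(H,G)=0$, then the first implication of \ref{basic}.4 fails for $C=G$. Otherwise we may assume $H\subset G$. Put $G_m=G\cap\frac1{m!}H$. The group $H$ has finite index in $G_m$, so the two have the same type and are isomorphic. Since $G$ is the increasing union of the $G_m$, there is an exact sequence $0\to\bigoplus H\to\bigoplus H\to G\to0$. It yields both implications of \ref{basic}.4.
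\end{proof}

\section{Acyclic complexes}

In this section $K$ is a connected complex.

\begin{Prop}\label{formal}
\par 1. A homotopy colimit of $K$-equivalences is a $K$-equivalence.
\par 2. The projection $Y\times K\to Y$ is a $K$-equivalence.
\par 3. If a $K$-equivalence $Y\to L$ factors through a $K$-acyclic space, then $L$ is $K$-acyclic.
\end{Prop}

\begin{proof}
The functor $\Map(-,N)$ turns homotopy colimits into homotopy limits, and $\Map(Y\times K,N)=\Map(Y,\Map(K,N))$. This gives 1) and 2).

For 3), let $Y\to Y'\to L$ be the factorization and let $N$ be $K$-null. Consider $\Map(L,N)\to\Map(Y',N)$. Following it by the map to $\Map(Y,N)$ gives a weak equivalence, and so does preceding it by $N\to\Map(L,N)$. Hence it is a weak equivalence, and so is $N\to\Map(L,N)$.
\end{proof}

The next lemma is the form of Quillen's Theorem A \cite{Qu} that we need.

\begin{Lem}\label{fiber}
Let $\phi:P\to P'$ be an order-preserving map of posets. If $\phi^{-1}(P'_{\le b})$ is $K$-acyclic for each $b\in P'$, then $\phi$ is a $K$-equivalence.
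\end{Lem}

\begin{proof}
As in the proof of Theorem A, $\phi$ is weakly equivalent to the map from $\operatorname{hocolim}_{b}\phi^{-1}(P'_{\le b})$ to the homotopy colimit over $P'$ of one-point spaces. Apply \ref{formal}.1.
\end{proof}

\begin{Prop}\label{em}
For a group $G$ and $k\ge1$ the following conditions are equivalent:
\par 1. $K(G,k)$ is $K$-acyclic.
\par 2. $H_*(K)\preceq\Sigma^kG$.
\end{Prop}

\begin{proof}
The homotopy groups of the space of pointed maps from $K$ to $K(C,j)$ are the groups $H^i(K;C)$ with $i\le j$. So, by \ref{basic}.1, $K(C,j)$ is $K$-null if and only if $\con_C(H_*(K))>j$.

1)$\implies$2). Suppose $\con_C(H_*(K))>j\ge1$. Then $K(C,j)$ is $K$-null, so $H^i(K(G,k);C)=0$ for $i\le j$. Since $\Sigma^kG$ is a summand of $H_*(K(G,k))$, we get $\con_C(\Sigma^kG)>j$.

2)$\implies$1). Take the $K$-equivalence $\eta:K(G,k)\to N=K(C,k)\times K(C',k+1)$ given by \ref{gem}. Both factors are retracts of $N$, so they are $K$-null. By 2),
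$$\Hom(G,C)=\Hom(G,C')=\Ext(G,C')=0.$$
The group $H_{k+1}(K(G,k))$ is zero for $k\ge2$ and is a quotient of $G\otimes G$ for $k=1$. In both cases it has no nonzero homomorphism to $C'$. Therefore $H^k(K(G,k);C)=H^{k+1}(K(G,k);C')=0$, and $\eta$ is null-homotopic.

As $N$ is $K$-null, composition with $\eta$ is injective on homotopy classes of maps $N\to N$. So the identity of $N$ is null-homotopic, and $K(G,k)$ is $K$-acyclic.
\end{proof}

\section{Extension theory and acyclic complexes}

Here we prove the easier half of the classification. The methods are the usual ones of extension theory (compare \cite{Dy1}, \cite{DD}). Cones and suspensions are unreduced.

\begin{Lem}\label{sub}
If $K\in AE(X)$, then $\Sigma K\in AE(X)$, and $K\in AE(U)$ for each open $U\subset X$.
\end{Lem}

\begin{proof}
Given a map from a closed subset of $X$ to $\Sigma K$, extend its suspension coordinate to $t:X\to[-1,1]$. Extend the map over $t^{-1}(0)$ with values in $K$. Then extend it over $t^{-1}[0,1]$ and $t^{-1}[-1,0]$ with values in the two cones.

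For the second claim, write $U$ as a union of sets $D_n$, closed in $X$, with $D_n\subset\Int D_{n+1}$. Extend over them one at a time.
\end{proof}

\begin{Thm}\label{suff}
Let $K=\bigvee_sK_s$ be a countable wedge of countable connected complexes, and let $L$ be a countable connected $K$-acyclic complex. If $K_s\in AE(X)$ for all $s$, then $L\in AE(X)$.
\end{Thm}

\begin{proof}
Define complexes $L_\alpha$ for $\alpha\le\omega_1$. Put $L_0=L$ and take unions at limit ordinals. Obtain $L_{\alpha+1}$ from $L_\alpha$ by attaching a cone along a cellular representative of every homotopy class of maps $\Sigma^iK_s\to L_\alpha$, for all $i\ge0$ and all $s$.

A map from a countable complex to $L_{\omega_1}$ has its image in some $L_\alpha$ with $\alpha<\omega_1$. Hence all maps $\Sigma^iK_s\to L_{\omega_1}$ are null-homotopic, so $L_{\omega_1}$ is $K$-null. Since $L$ is $K$-acyclic, the inclusion $L\to L_{\omega_1}$ is null-homotopic, and the null-homotopy lies in some $L_\alpha$ with $\alpha<\omega_1$. So every map from a closed subset of $X$ to $L$ extends to a map $X\to L_\alpha$. It remains to prove the following for all $\alpha<\omega_1$.

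\smallskip
$(*)_\alpha$ If $F\subset Y$ are closed in $X$, then every map $f:Y\to L_\alpha$ with $f(F)\subset L$ is homotopic rel $F$ to a map into $L$.
\smallskip

We use induction on $\alpha$. Suppose $\alpha=\beta+1$. Let $S$ be the base of one of the attached cones, and let $Y_S$ be the preimage of the closed half of that cone containing the vertex. The sets $Y_S$ form a discrete family of closed sets. By \ref{sub}, $S\in AE(Y_S)$. So we can redefine $f$ on $Y_S$ to take values in the middle level $S\times\{1/2\}$, keeping it fixed on the preimage of that level. The half cone is contractible, so this change is a homotopy rel that preimage. Now push the map radially into $L_\beta$ and apply $(*)_\beta$.

Suppose $\alpha$ is the limit of $\alpha_1<\alpha_2<\cdots$. Each point $x\in Y$ has a neighborhood mapped into some $L_{\alpha_n}$. Otherwise there would be points $x_n\to x$ with $f(x_n)\notin L_{\alpha_n}$, whereas a compact set lies in a finite subcomplex. Hence $Y$ is a union of closed sets $D_n$ with $D_n\subset\Int D_{n+1}$ and $f(D_n)\subset L_{\alpha_n}$. Interiors are taken in $Y$, and $D_0=\emptyset$.

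Starting with $f_0=f$, we construct maps $f_n$ with $f_n(F\cup D_n)\subset L$ and $f_n(D_m)\subset L_{\alpha_m}$ for all $m$. By $(*)_{\alpha_{n+1}}$, the restriction $f_n|D_{n+1}$ can be deformed into $L$ rel $D_n\cup(F\cap D_{n+1})$. Extend that homotopy over $D_{n+2}$ within $L_{\alpha_{n+2}}$, keeping it stationary on $F$ and on the frontier of $D_{n+2}$. Let it be stationary outside $D_{n+2}$, and let $f_{n+1}$ be its final map. The $n$-th homotopy is stationary on $F\cup D_n$, so the infinite concatenation is continuous and proves $(*)_\alpha$.
\end{proof}

\section{Towers of open sets}

In this section $K$ is a countable connected complex. We give $Q=[0,1]^\omega$ the metric $d(x,y)=\sum_{n\ge1}2^{-n}|x_n-y_n|$, whose balls are convex, and we give $Q^i$ the maximum metric. The projection of $Q^j$ or $Q^\omega$ onto its first $i$ factors is denoted by $p_i$.

\begin{Def}
A {\bf $K$-tower} is a sequence of nonempty open sets $X_i\subset Q^i$, $i\ge1$, with the following properties:
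\par 1. $p_i(X_{i+1})=X_i$.
\par 2. $X_{i+1}\cap(V\times Q)$ is $K$-acyclic for each nonempty convex open $V\subset X_i$.

Its {\bf limit} is $X=\{x\in Q^\omega\mid p_i(x)\in X_i\text{ for all }i\}$.
\end{Def}

The limit is a $G_\delta$-subset of $Q^\omega$, hence Polish, and $p_i(X)=X_i$ for all $i$.

By \ref{open}, we can fix a proper open subset $K'\subset Q$ that is homotopy equivalent to $K$. Say that $y\in Q$ is {\bf near} $y_0\in K'$ if $d(y,y_0)<d(y_0,Q\setminus K')$. The points near $y_0$ form a convex subset of $K'$. So a map that is pointwise near a map $f$ into $K'$ is homotopic to $f$ in $K'$.

\begin{Lem}\label{step}
Let $X_i\subset Q^i$ be open, let $F$ be closed in $X_i$, and let $h:X_i\to Q$ be a map with $h(F)\subset K'$. Put
$$X_{i+1}=\{(x,y)\in X_i\times K'\mid x\notin F\text{ or }y\text{ is near }h(x)\}.$$
Then $X_{i+1}$ is open in $Q^{i+1}$ and satisfies conditions 1 and 2 above. Moreover, there is a map $g:X_{i+1}\to K'$ that equals $h\circ p_i$ over $F$.
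\end{Lem}

\begin{proof}
The complement of $X_{i+1}$ in $X_i\times K'$ is relatively closed, and all fibers are nonempty. Let $V\subset X_i$ be nonempty, convex and open, and put $O=V\cap h^{-1}(K')$. The preimage of $V$ in $X_{i+1}$ is the union of the open sets
$$Y_1=(V\setminus F)\times K',\qquad Y_2=\{(x,y)\mid x\in O,\ y\text{ is near }h(x)\}.$$
The projections $Y_2\to O$ and $Y_1\cap Y_2\to O\setminus F$ are homotopy equivalences, by the linear deformation onto the graph of $h$. The projection $Y_1\to V\setminus F$ is a $K$-equivalence by \ref{formal}.2. By \ref{cover} and \ref{formal}.1, $Y_1\cup Y_2\to V$ is a $K$-equivalence. Since $V$ is contractible, condition 2 follows.

The last coordinate is a map $X_{i+1}\to K'$ that is homotopic to $h\circ p_i$ over $F$. The homotopy extension theorem gives $g$.
\end{proof}

\begin{Prop}\label{exist}
There is a $K$-tower with $X_1=Q$ whose limit $X$ satisfies $K\in AE(X)$.
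\end{Prop}

\begin{proof}
Fix the following countable families. Their members will be called {\bf standard}, and each member depends on finitely many factors of $Q^\omega$.
\par a. A family of compact subsets of $Q^\omega$, containing $\emptyset$ and closed under finite unions, whose interiors form a base.
\par b. For each pair of disjoint standard sets, a map $u:Q^\omega\to[0,1]$ equal to $1$ on the first and to $0$ on the second.
\par c. A uniformly dense family of maps $\phi:Q^\omega\to Q$.

\smallskip
{\it The construction.} A {\bf task} is a quadruple $(E,u,\phi,k)$, where $E$, $u$, $\phi$ are standard and $k\ge1$. List all tasks, with repetitions allowed, so that in the $i$-th task $k\le i$ and $E,u,\phi$ depend only on the first $i$ factors.

We construct sets $X_i$ and maps $g_i:X_i\to K'$, starting with $X_1=Q$ and a constant map $g_1$. Each $g_k$ is also regarded as a map on the later stages and on the limit. At stage $i$, use the $i$-th task to form
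$$h=u\,g_k+(1-u)\phi:X_i\to Q.$$
If $h$ maps $p_i(E)\cap X_i$ into $K'$, let $F=p_i(E)\cap X_i$. Otherwise let $F=\emptyset$. Lemma \ref{step} gives $X_{i+1}$ and $g_{i+1}$. Since $p_i(X)=X_i$, the limit $X$ has the following property.

\smallskip
$(\dagger)$ If $h=u\,g_k+(1-u)\phi$ maps $E\cap X$ into $K'$, where $E,u,\phi$ are standard, then $h=g_l$ on $E\cap X$ for some $l$.
\smallskip

{\it The extension property.} Let $F$ be closed in $X$ and let $f:F\to K'$. For $a\in F$ choose an open neighborhood $O_a$ of $a$ in $Q^\omega$ such that $f(a)$ is near $f(x)$ for all $x\in F\cap O_a$. Let $\{\psi_a\}$ be a locally finite partition of unity on $\bigcup O_a$ subordinate to these sets. The map $\sum\psi_af(a)$ is near $f$ on $F$, so it takes an open neighborhood of $F$ into $K'$. Replacing $f$ by this homotopic map, we may assume that $f:O\to K'$ is defined on an open set $O\subset Q^\omega$ containing $F$.

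Let $\bar F$ be the closure of $F$ in $Q^\omega$. The open set $Z=Q^\omega\setminus(\bar F\setminus O)$ contains $X$, because $\bar F\cap X=F$. Write $Z=\bigcup_{j\ge1}D_j$ with $D_j$ standard and $D_j\subset\Int D_{j+1}$, and put $D_0=D_{-1}=\emptyset$. For $j\ge1$ choose a standard set $E_j$ with
$$\bar F\cap(D_j\setminus\Int D_{j-1})\subset E_j\subset O\setminus D_{j-2}.$$
Put $F_j=E_1\cup\dots\cup E_j$ and $F_0=\emptyset$. The sets $F_j$ cover $F$.

We construct maps $h_j$ from the list $g_1,g_2,\dots$ such that $h_j$ is near $f$ on $F_j\cap X$ and $h_{j+1}=h_j$ on $D_{j-1}\cap X$. Put $h_0=g_1$. Given $h_j$, choose a standard $u$ equal to $1$ on $D_{j-1}$ and to $0$ on $E_{j+1}$. Choose a standard $\phi$ that is near $f$ on the compact set $F_{j+1}$. Put $h=u\,h_j+(1-u)\phi$.

On $D_{j-1}\cap X$ we have $h=h_j$. On $F_j\cap X$ the map $h$ is near $f$ by convexity, and on $E_{j+1}\cap X$ it equals $\phi$. So $(\dagger)$ applies to $E=D_{j-1}\cup F_{j+1}$ and gives $h_{j+1}$.

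The sequence $h_j$ is locally eventually constant. Its limit is a map $X\to K'$ that is near $f$ on $F$. By the homotopy extension theorem, $f|F$ extends over $X$.
\end{proof}

We now show that the limit of a $K$-tower has no extension properties other than those forced by \ref{suff}.

\begin{Def}
Given a $K$-tower with limit $X$, let $\B_i$ be the set of nonempty convex open subsets of $Q^i$ that have diameter less than $2^{-i}$ and closure in $X_i$. Let $\B$ be the disjoint union of the $\B_i$. For $V\in\B_i$ and $V'\in\B_j$, write $V'\le V$ if $j\ge i$ and $p_i(V')\subset V$. For $V\in\B_i$ put $\hat V=X\cap p_i^{-1}(V)$. For open $U\subset X_i$ put $\B_i(U)=\{V\in\B_i\mid V\subset U\}$.
\end{Def}

The projection $p_i$ takes $\B_j$ into $\B_i$ for $j\ge i$, and $p_i(\hat V)=V$ for $V\in\B_i$. The family $\B_i(U)$ covers $U$ and is closed under nonempty pairwise intersections. So, by \ref{cover}, the poset $\B_i(U)$ is weakly equivalent to $U$.

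\begin{Lem}\label{bar}
Let $\mathcal W$ be an open cover of the limit $X$ of a $K$-tower. Let $\cS$ be the set of all $V\in\B$ such that $\hat V$ lies in a member of $\mathcal W$. Then the poset
$$\cS(U)=\{V\in\cS\mid p_1(V)\subset U\}$$
is $K$-acyclic for each contractible open set $U\subset X_1$.
\end{Lem}

\begin{proof}
For $V\in\B_i$ put $T(V)=\{V'\in\cS\mid V'\le V\}$ and $T'(V)=T(V)\setminus\B_i$. Call $V$ {\bf good} if $T(V)$ is $K$-acyclic. The {\bf children} of $V$ are the elements of $\B_{i+1}$ below $V$. Every $V\in\cS$ is good, since it is the greatest element of $T(V)$. Also, $\cS$ is closed downwards.

\smallskip
{\it Step 1. If all children of $V\in\B_i$ are good, then $T'(V)$ is $K$-acyclic.}

The children form the poset $\B_{i+1}(X_{i+1}\cap(V\times Q))$, which is $K$-acyclic by the definition of a $K$-tower. The projection $p_{i+1}$ maps $T'(V)$ to this poset, and the preimage of the set of elements below a child $V'$ is $T(V')$. Apply \ref{fiber}.

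\smallskip
{\it Step 2. If all children of $V\in\B_i$ are good, then $V$ is good.}

Apply \ref{fiber} to the inclusion $T'(V)\to T(V)$. Let $V'\in T(V)$. If $V'\notin\B_i$, the relevant preimage is $T(V')$, which is contractible. If $V'\in\B_i$, the preimage is $T'(V')$. The children of $V'$ belong to $\cS$, so $T'(V')$ is $K$-acyclic by Step 1. Thus the inclusion is a $K$-equivalence, and its domain is $K$-acyclic by Step 1.

\smallskip
{\it Step 3. Every element of $\B$ is good.}

Otherwise Step 2 gives a sequence $V_i\ge V_{i+1}\ge\cdots$ with $V_j\in\B_j$ and no $V_j$ good. For each $m$, the closures of the sets $p_m(V_j)$, for large $j$, form a decreasing sequence of nonempty compact subsets of $X_m$ with diameters tending to zero. Their intersection points are compatible, so they define a point $x\in X$. Every neighborhood of $x$ contains $\hat V_j$ for large $j$. Hence $V_j\in\cS$ for large $j$, and such a $V_j$ is good. This is a contradiction.

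\smallskip
Finally, consider $p_1:\cS(U)\to\B_1(U)$. The preimage of the set of elements below $V$ is $T(V)$. By Step 3 and \ref{fiber} this map is a $K$-equivalence, and its target is contractible.
\end{proof}

\begin{Prop}\label{nec}
Let $X$ be the limit of a $K$-tower with $X_1=Q$, and let $L$ be a countable connected complex. If $L\in AE(X)$, then $L$ is $K$-acyclic.
\end{Prop}

\begin{proof}
We may assume that $L$ is a locally finite simplicial complex. For a simplex $\tau$ of $L$, let $\St\tau$ be the intersection of the open stars of its vertices. It is contractible.

Write $X_1=Q'\times[0,1]$, where $Q'$ is a Hilbert cube. By \ref{open}, there is an open set $U_0\subset Q'$ homeomorphic to $L\times Q\times[0,1)$. Let $f_0:U_0\to L$ be the projection, and let $\rho(x)\le1$ be the distance from $x\in Q'$ to $Q'\setminus U_0$. Put
\begin{align*}
W&=X_1\setminus\big((Q'\setminus U_0)\times\{0\}\big),\\
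F&=\{(x,t)\mid x\in U_0,\ t\le\rho(x)\},\\
U&=\{(x,t)\mid x\in U_0,\ t<\rho(x)\}.
\end{align*}
The set $W$ is open, and it is contractible since it deforms to $Q'\times\{1\}$. The set $F$ is closed in $W$, and $U\subset F$ is open. Define $f:F\to L$ by $f(x,t)=f_0(x)$. For each simplex $\tau$, the open set $U_\tau=U\cap f^{-1}(\St\tau)$ is contractible.

The sets $X_i\cap p_1^{-1}(W)$ form a $K$-tower whose limit is $X'=X\cap p_1^{-1}(W)$. From now on $\B$ refers to this tower. By \ref{sub}, $L\in AE(X')$. So $f\circ p_1$ extends from $X'\cap p_1^{-1}(F)$ to a map $g:X'\to L$.

Let $\cS$ be the poset of \ref{bar} for the cover of $X'$ by the preimages under $g$ of the open stars of vertices. For $V\in\cS$ put
$$\theta(V)=\{v\mid g(\hat V)\subset\St v\}.$$
This set of vertices is nonempty, and it spans a simplex because $\hat V\ne\emptyset$. Thus $\theta$ is an order-preserving map from $\cS$ to the poset $P$ of simplices of $L$ ordered by reverse inclusion. The order complex of $P$ is the barycentric subdivision of $L$.

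If $p_1(V)\subset U$, then $g(\hat V)=f(p_1(V))$. Hence
$$\{V\in\cS(U)\mid\theta(V)\supset\tau\}=\cS(U_\tau),$$
and this poset is $K$-acyclic by \ref{bar}. By \ref{fiber}, $\theta|\cS(U):\cS(U)\to P$ is a $K$-equivalence. It factors through $\cS=\cS(W)$, which is $K$-acyclic by \ref{bar}. By \ref{formal}.3, $L$ is $K$-acyclic.
\end{proof}

\section{Realization of extension types}

\begin{Thm}\label{main}
For each countable connected complex $K$ there is a Polish space $X_K$ such that the following conditions are equivalent for all countable connected complexes $L$:
\par 1. $L$ is $K$-acyclic.
\par 2. $K\in AE(X)$ implies $L\in AE(X)$ for every metrizable space $X$.
\par 3. $L\in AE(X_K)$.
\end{Thm}

\begin{proof}
Let $X_K$ be the space of \ref{exist}. Then 1)$\implies$2) is \ref{suff}, 2)$\implies$3) holds because $K\in AE(X_K)$, and 3)$\implies$1) is \ref{nec}.
\end{proof}

\begin{Thm}[Realization Theorem]\label{realize}
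For each countable positive graded group $A$ there is a Polish space $X_A$ such that, for all countable positive graded groups $B$,
$$\dim_BX_A\le0\iff A\preceq B.$$
If $A(m)=\Z$, then $X_A$ can be chosen with $\dim X_A\le m$.
\end{Thm}

\begin{proof}
For $k\ge1$ use a countable free resolution of $A(k)$ to build a connected complex, with cells of dimensions $0$, $k$ and $k+1$, whose homology is $\Sigma^kA(k)$. If $A(m)=\Z$, take $S^m$ in degree $m$. Let $K$ be the wedge of these complexes, so that $H_*(K)=A$, and put $X_A=X_K$.

By \ref{main} and \ref{em}, $\dim_{B(k)}X_A\le k$ if and only if $A\preceq\Sigma^kB(k)$. Now apply \ref{basic}.3. If $A(m)=\Z$, then $S^m$ is a retract of $K$, so $S^m\in AE(X_A)$.
\end{proof}

\begin{Thm}\label{compare}
The following conditions are equivalent for countable positive graded groups $A$ and $B$:
\par 1. $A\preceq B$.
\par 2. $\dim_AX\le0$ implies $\dim_BX\le0$ for all metrizable $X$.
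\par 3. $\dim_AX\le0$ implies $\dim_BX\le0$ for all Polish $X$.
\end{Thm}

\begin{proof}
1)$\implies$2). Let $K=\bigvee_kK(A(k),k)$, using countable models. Since $A$ is a summand of $H_*(K)$, we have $H_*(K)\preceq A\preceq\Sigma^jB(j)$ for all $j$. By \ref{em}, each $K(B(j),j)$ is $K$-acyclic. Apply \ref{suff}.

2)$\implies$3) is trivial. For 3)$\implies$1), take $X=X_A$.
\end{proof}

\begin{Cor}\label{groups}
The following conditions are equivalent for nonzero countable groups $G$ and $H$:
\par 1. $\dim_GX\le\dim_HX$ for all metrizable $X$.
\par 2. $\dim_GX\le\dim_HX$ for all Polish $X$ with $\dim X\le3$.
\par 3. For every group $C$: if $\Hom(H,C)=0$, then $\Hom(G,C)=0$; and if $\Hom(H,C)=\Ext(H,C)=0$, then $\Ext(G,C)=0$.
\end{Cor}

\begin{proof}
3)$\implies$1). By \ref{basic}.4 and \ref{compare}, $\dim_HX\le k$ implies $\dim_GX\le k$ for $k\ge1$. For $k=0$ both inequalities say that $\dim X\le0$.

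1)$\implies$2) is trivial.

2)$\implies$3). If 3) fails, there is a group $C$ with $\con_C(\Sigma^1G)<\con_C(\Sigma^1H)$. The left side is then at most $2$. So $A=\Sigma^1H\oplus\Sigma^3\Z$ does not satisfy $A\preceq\Sigma^1G$. The space $X_A$ has $\dim X_A\le3$ and $\dim_HX_A\le1<\dim_GX_A$.
\end{proof}

\begin{Rem}
For compact spaces the corresponding criterion has $\otimes$ and $\Tor$ in place of $\Hom$ and $\Ext$ (see \cite{Dy2}).
\end{Rem}

\begin{Cor}\label{tool}
Let $G$ and $H$ be nonzero countable groups with $\Hom(H,G)=0$, and let $k\ge1$. There is a Polish space $X$ such that $\dim X=\dim_GX=k+1$ and $\dim_{H'}X=k$ for each nonzero direct summand $H'$ of $H$.
\end{Cor}

\begin{proof}
Put $A=\Sigma^kH\oplus\Sigma^{k+1}\Z$ and $X=X_A$. Then $\dim X\le k+1$ and $\dim_{H'}X\le k$. Since $\con_G(A)=k+1>\con_G(\Sigma^kG)$, we have $\dim_GX>k$. As $\dim_GX\le\dim X$, both numbers equal $k+1$.

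If $k\ge2$, then $\con_{H'}(A)>\con_{H'}(\Sigma^{k-1}H')$, so $\dim_{H'}X>k-1$. If $k=1$, the same inequality holds because $\dim X>0$.
\end{proof}

\section{Applications}

\begin{Thm}[Failure of the First Bockstein Theorem]\label{fail}
For each $n\ge2$ there is a Polish space $X$ such that $\dim X=\dim_\Z X=n$ and $\dim_HX=n-1$ for every Bockstein group $H$. In particular, $X$ is not a Bockstein space.
\end{Thm}

\begin{proof}
No Bockstein group has a nonzero homomorphism to $\Z$. Apply \ref{tool} to the direct sum of all Bockstein groups, with $G=\Z$ and $k=n-1$.
\end{proof}

The other inequality in \eqref{bock} fails too. Recall that $\Z_{(p)}\in\sigma(H)$ whenever $H$ is torsion-free and not divisible by $p$.

\begin{Thm}\label{failtwo}
For each prime $p$ and each $n\ge2$ there are a torsion-free group $H$ of rank two with $\Z_{(p)}\in\sigma(H)$ and a Polish space $X$ such that $\dim_HX=n-1$ and $\dim_{\Z_{(p)}}X=\dim X=n$.
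\end{Thm}

\begin{proof}
Let $\xi$ be an irrational $p$-adic integer, and let $H$ be the group of $p$-adic integers lying in $\Q+\Q\xi$. It is not divisible by $p$, and for every $j$ each element of $H$ is congruent to an integer modulo $p^jH$. Hence any homomorphism $\phi:H\to\Z_{(p)}$ satisfies $\phi(x)=x\phi(1)$. Taking $x=\xi$ shows that $\phi(1)=0$. Thus $\Hom(H,\Z_{(p)})=0$, and \ref{tool} applies.
\end{proof}

On compacta, the dimension with coefficients in a subgroup of $\Q$ depends only on the set of primes by which that subgroup is divisible. On Polish spaces it determines the subgroup up to isomorphism.

\begin{Thm}\label{types}
Let $G$ and $H$ be nonzero subgroups of $\Q$.
\par 1. If $H$ embeds in $G$, then $\dim_GX\le\dim_HX$ for all metrizable $X$.
\par 2. Otherwise there is a $2$-dimensional Polish space $X$ with $\dim_HX=1$ and $\dim_GX=2$.
\end{Thm}

\begin{proof}
1) follows from \ref{rankone}, \ref{basic}.4 and \ref{groups}. 2) follows from \ref{tool}.
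\end{proof}

The next theorem answers Alexandroff's question for Polish spaces. The groups in it may have any cardinality.

\begin{Thm}[Nonexistence of a countable basis]\label{nobasis}
Let $\mathcal F$ be a countable family of nonzero Abelian groups. There are $2$-dimensional Polish spaces $X$, $Y$ and a subgroup $G\subset\Q$ such that $\dim_HX=\dim_HY$ for all $H\in\mathcal F$, but $\dim_GX\ne\dim_GY$.
\end{Thm}

\begin{proof}
Let $T$ be an uncountable family of infinite sets of primes, any two of which have finite intersection. For $t\in T$ let $G_t\subset\Q$ be generated by the numbers $1/p$ with $p\in t$. Then $\Hom(G_t,\Z)=0$, and $\Hom(G_s,G_t)=0$ for $s\ne t$.

For a countable set $S\subset T$, let $\mathcal C_S$ be the class of $2$-dimensional Polish spaces with $\dim_{G_s}=1$ for all $s\in S$. It is nonempty by \ref{tool}, and it is closed under countable topological sums. On this class each $\dim_H$, $H\ne0$, takes only the values $1$ and $2$.

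Let $\mathcal F_1$ consist of those $H\in\mathcal F$ for which there is a countable set $S_H$ such that $\dim_H=1$ throughout $\mathcal C_{S_H}$. Choose a nonempty countable set $S\subset T$ containing all these $S_H$, and choose $t\in T\setminus S$.

For each $H\in\mathcal F\setminus\mathcal F_1$ some member of $\mathcal C_{S\cup\{t\}}$ has $\dim_H=2$. Taking a topological sum, we get $X\in\mathcal C_{S\cup\{t\}}$ with $\dim_HX=2$ for all such $H$. By \ref{tool}, applied to $\bigoplus_{s\in S}G_s$ and $G_t$, there is $X'\in\mathcal C_S$ with $\dim_{G_t}X'=2$. Put $Y=X\sqcup X'$.

Both $X$ and $Y$ belong to $\mathcal C_S$. So both have $\dim_H=1$ for $H\in\mathcal F_1$, and both have $\dim_H=2$ for the remaining $H\in\mathcal F$. However, $\dim_{G_t}X=1$ and $\dim_{G_t}Y=2$.
\end{proof}

The Menger--Urysohn inequality
$$\dim_G(Y\cup Y')\le\dim_GY+\dim_GY'+1$$
holds in metrizable spaces when $G$ is a ring with unity \cite{Dy1}, and it fails for the torsion group $\Q/\Z$ \cite{DRS}. It can also fail for torsion-free coefficients.

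\begin{Thm}\label{union}
Let $G\subset\Q$ be generated by the reciprocals of all primes. There is a finite-dimensional Polish space $X=Y\cup Y'$ with $\dim_GY\le1$, $\dim_GY'\le1$ and $\dim_GX\ge4$.
\end{Thm}

\begin{proof}
Let $M$ be a countable connected complex with $H_*(M)=\Sigma^1G$. Put $K=M\vee S^2$ and $X=X_{K*K}$. The sphere $S^5$ is a retract of $K*K$, so $\dim X\le5$. By \ref{split}, $X=Y\cup Y'$ with $K\in AE(Y)$ and $K\in AE(Y')$. By \ref{em}, $K(G,1)$ is $K$-acyclic. So \ref{main} gives $\dim_GY\le1$ and $\dim_GY'\le1$.

The first nonzero homology group of $K*K$ is $H_3=G\otimes G$. This is the subgroup of $\Q$ generated by the numbers $1/p^2$, and it has no nonzero homomorphism to $G$. Therefore $\con_G(H_*(K*K))>3=\con_G(\Sigma^3G)$. By \ref{em} and \ref{main}, $\dim_GX>3$.
\end{proof}

\end{document}
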